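\documentclass[12pt, reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ht}{\operatorname{ht}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sc}{\operatorname{Scal}}
\newcommand{\bp}{\overline{\partial}}
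\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{An effective Donaldson--Uhlenbeck--Yau theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a projective manifold defined over a number field, with a K\"ahler metric in the hyperplane class. Let $E$ be a stable bundle given as the kernel of a matrix $\Psi$ of polynomials, and let $h_0$ be the induced metric. We prove that the Hermitian--Einstein metric of $E$ can be normalized so that
$$
e^{-D}h_0\leq h_E\leq e^{D}h_0,\qquad D=CN^C\Ht(\Psi),
$$
where $N$ bounds the size and degree of $\Psi$, $\Ht(\Psi)$ is its height, and $C$ does not depend on the bundle. For semistable $E$, the iteration of Fan, Xiong, Yang and Yau reaches an approximate Hermitian--Einstein metric in polynomially many steps. The proofs use no compactness argument for metrics on $E$. They also show that slope stability on a fixed projective manifold over $\Q$ can be decided in polynomial time.
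\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Donaldson--Uhlenbeck--Yau theorem (\cite{Don85,UY86,Don87}, see also \cite{NS65,Sim88}) provides a Hermitian--Einstein metric on every stable bundle. Fan, Xiong, Yang and Yau \cite{FXYY26} recently constructed this metric by an iteration; see also \cite{CSZ26}. In all these proofs the $C^0$-estimate rests on a compactness argument. They do not tell us how large the metric is, or how long the iteration has to run. We answer both questions on projective manifolds, in terms of the equations of the bundle.

Let $M\subset\PP^{n_0}$ be a connected projective manifold of dimension $n$, let $L=\cO(1)|_M$, and let $\omega_g$ be any K\"ahler metric in $2\pi c_1(L)$. After a twist by a power of $L$, every holomorphic vector bundle on $M$ has the form
\begin{equation}\label{presentation}
E=\ker\left(\Psi:\cO_M^{\oplus q}\to (L^{d})^{\oplus p}\right),
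\end{equation}
where $\Psi$ is a matrix of homogeneous polynomials of degree $d\geq1$ with constant rank on $M$. We assume $r=\rk(E)\geq2$, put
$$N=p+q+d,$$
and denote by $h_0$ the restriction to $E$ of the standard metric of $\C^q$. Suppose that $M$ is defined over a number field $\Bbbk_0\subset\C$, and that the coefficients of $\Psi$ are algebraic integers in a number field $\Bbbk$ with $\Bbbk_0\subset\Bbbk\subset\C$. If $B\geq1$ bounds the absolute values of all their conjugates, we set
$$\Ht(\Psi)=[\Bbbk:\Q]\,(1+\log B).$$
For a Hermitian metric $h$ we write $S^h=\Lambda_{\omega_g}(\sqrt{-1}R^h)$ and $K^h=S^h\cdot h^{-1}$. The Hermitian--Einstein equation is $S^h=\lambda_Eh$, where
$$\lambda_E=\frac{2\pi n\int_Mc_1(E)\wedge\omega_g^{n-1}}{r\int_M\omega_g^n}.$$

\begin{thm}\label{main}
Let $M$ be defined over a number field. There is a constant $C$, depending only on $M\subset\PP^{n_0}$ and $\omega_g$, with the following properties for every $\Psi$ as above.
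\begin{enumerate}
\item Let $E$ be stable and put $D=CN^C\Ht(\Psi)$. Then the Hermitian--Einstein metric $h_E$ can be scaled so that
\begin{equation}\label{main estimate}
e^{-D}h_0\leq h_E\leq e^Dh_0.
\end{equation}
Moreover, every smooth endomorphism $u$ of $E$ with $\int_M\tr u\,\omega_g^n=0$ satisfies
\begin{equation}\label{gap}
\int_M|\bp u|_{h_E}^2\,\omega_g^n\geq e^{-D}\int_M|u|^2_{h_E}\,\omega_g^n.
\end{equation}
\item Let $E$ be semistable, let $0<\gamma\leq1$, and put $D_\gamma=C(N/\gamma)^C\Ht(\Psi)$. Then the solution of $S^h=(\lambda_E-\gamma)h+h_0$ satisfies
$$e^{-D_\gamma}h_0\leq h\leq e^{D_\gamma}h_0.$$
\end{enumerate}
\end{thm}

\begin{remark}
Nothing is assumed about the curvature of $h_0$, or about the distance from $E$ to the boundary of its moduli space. The linear dependence on the height is optimal. Indeed, take $M=\PP^n$, $n\geq2$, with the Fubini--Study metric, and $\Psi=(tx_0,x_1,\dots,x_n)$ with $t$ a positive integer. Then $E\cong\Omega^1(1)$, and $h_E$ is the restriction of $t^2|v_0|^2+|v_1|^2+\dots+|v_n|^2$. Looking at the point $[0:\dots:0:1]$, one sees that \eqref{main estimate} forces $D\geq\log t$.
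\end{remark}

For $\mu>0$, the iteration of \cite{FXYY26} starting from $h_0$ is
\begin{equation}\label{iteration}
\Lambda_{\omega_g}\left(\sqrt{-1}R^{h_{m+1}}\right)=(\lambda_E-\mu)h_{m+1}+\mu h_m.
\end{equation}
Below, $\|\cdot\|_{C^0}$ is the maximum over $M$ of the absolute values of the eigenvalues.

\begin{thm}\label{iteration theorem}
In the setting of Theorem \ref{main}, put $N_\mu=(\mu+\mu^{-1})N$. There is a constant $C$, depending only on $M\subset\PP^{n_0}$ and $\omega_g$, such that the following hold.
\begin{enumerate}
\item If $E$ is semistable and $0<\eps\leq1$, then
$$\|K^{h_m}-\lambda_E\id_E\|_{C^0}\leq\eps\qquad\text{for all }m\geq C(N_\mu/\eps)^C\Ht(\Psi).$$
\item If $E$ is stable, $h_\infty=\lim h_m$ and $D'=CN_\mu^C\Ht(\Psi)$, then for all $m\geq1$
$$\|\log(h_m\cdot h_\infty^{-1})\|_{C^0}\leq e^{D'}\exp\left(-e^{-D'}m\right).$$
\end{enumerate}
\end{thm}

These results come from a finite-dimensional test for stability, which needs no arithmetic hypothesis. In \eqref{test matrix} we attach to $\Psi$ explicit linear maps $\Phi_T$ between Hermitian spaces of dimension at most $CN^C$. They depend on an auxiliary matrix $T$ of polynomials, and their entries are affine in the coefficients of $\Psi$ and $T$. Let $\sigma(T)$ be the least singular value of $\Phi_T$ divided by $1+\|T\|$, and put
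$$\mathfrak c(\Psi)=\log\frac{\max_M|\wedge^{q-r}\Psi|}{\min_M|\wedge^{q-r}\Psi|}.$$

\begin{thm}\label{criterion}
Let $M$ and $\Psi$ be defined over $\C$. Then $E$ is stable if and only if $\Phi_T$ is injective for some $T$. For any such $T$, the estimate \eqref{main estimate} holds with
\begin{equation}\label{D formula}
D=CN^C+2\mathfrak c(\Psi)+2r\log^+\frac1{\sigma(T)},
\end{equation}
where $C$ depends only on $M\subset\PP^{n_0}$ and $\omega_g$.
\end{thm}

\begin{cor}\label{decision}
Fix a projective manifold $M\subset\PP^{n_0}$ defined over $\Q$. There is a deterministic algorithm which, given a matrix $\Psi$ of constant rank with integer coefficients, decides whether $\ker\Psi$ is slope stable in time polynomial in $N$ and $\log B$.
\end{cor}

\begin{remark}
We know of no earlier bound for $h_E$ that is explicit in the equations of a general stable bundle. The closest analytic work is that of Hashimoto and Keller \cite{HK18,HK19}. They proved that Donaldson's functional is coercive on Fubini--Study metrics, and deduced the existence of $h_E$ from a hypothesis that this coercivity is uniform. Algorithms for semistability of kernel bundles were given by Kaid and Kasprowitz \cite{KK11} on projective spaces and by Brenner and Steinbuch \cite{BrS21} on curves. They pass through exterior or symmetric powers, whose ranks grow exponentially. Polynomial bounds are not a general feature of moment map problems: Franks and Reichenbach \cite{FR21} found exponential lower bounds for tensor scaling.
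\end{remark}

\begin{remark}
We borrow several ideas. The comparison of metrics with $L^2$-norms on sections goes back to \cite{Don01,Wan02}, and bounds for Bergman kernels by the mean value inequality appear in \cite{Ber04}. Semistability was tested by counting sections in \cite{Sim94}, and by determinants and Kronecker modules in \cite{Fal93,ACK07}. The use of an integral semi-invariant to bound the running time of an iteration is modelled on the work of Garg, Gurvits, Oliveira and Wigderson \cite{GGOW20} on operator scaling.

Two further ingredients connect these ideas. One is a Bergman kernel bound that is sharp in its first two terms and involves only the mean curvature (Lemmas \ref{entropy} and \ref{bergman}). The other is the auxiliary sheaf $\cG$ in \eqref{case S}, which turns strict stability into the injectivity of a single matrix.
\end{remark}

\begin{remark}
We use the existence theorem of Bando and Siu \cite{BS94}, so this is not a new proof of existence. The method needs a polarization, and it does not cover general K\"ahler or Gauduchon metrics. Theorem \ref{iteration theorem} counts steps of \eqref{iteration}, each of which is an elliptic equation. We have not tried to optimize the exponents.
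\end{remark}

\section{A priori estimates}

In this section $M$ and $\Psi$ are defined over $\C$, and no stability is assumed. The letters $C$ and $c$ denote positive constants that depend only on $M\subset\PP^{n_0}$ and $\omega_g$ and may change from line to line. We fix a metric on $L$ with curvature $\omega_g$ and integrate against $dV=\omega_g^n/n!$. The operator $\Delta_\C=\Lambda_{\omega_g}\sqrt{-1}\partial\bp$ is half the Laplace--Beltrami operator, and $p_t(x,x')$ is the kernel of $e^{t\Delta_\C}$. We write
$$A_j=H^0(M,L^j),\qquad a_j=\dim A_j,\qquad V_j=H^0(M,E\otimes L^j)\subset A_j^{q}.$$
Pointwise norms $|\cdot|$ and $L^2$-norms $\|\cdot\|$ refer to $h_0$, or to the standard metric of $\C^q$, unless a subscript names another metric. For a metric $h$ on $E$, let $e^{\ell_1}\leq\dots\leq e^{\ell_r}$ be the eigenvalues of $H=h\cdot h_0^{-1}$. For a torsion-free sheaf $\cF\neq0$ put
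$$\nu(\cF)=\frac{c_1(\cF)\cdot c_1(L)^{n-1}}{d_M\rk(\cF)},\qquad d_M=c_1(L)^n,$$
and let $\nu_{\max}(\cF)$ be the maximum of $\nu$ over the nonzero subsheaves of $\cF$. We write $\nu=\nu(E)$, so that $\lambda_E=n\nu$.

For a holomorphic section $s$ of any Hermitian bundle and any $\tau>0$, the Bochner formula gives
\begin{equation}\label{bochner}
\Delta_\C\log(|s|_h^2+\tau)\geq-\frac{S^h(s,s)}{|s|_h^2+\tau}.
\end{equation}
Passing to direct sums, one gets the same inequality for sums of squared norms.

\begin{lemma}\label{mean value}
Let $u\not\equiv-\infty$ be quasi-subharmonic with $\Delta_\C u\geq-\alpha$, where $\alpha\geq0$. Then
\begin{equation}\label{submean}
u(x)\leq t\alpha+\int_Mp_t(x,\cdot)\,u,\qquad \int_M(\sup u-u)\leq C\alpha.
\end{equation}
In particular, if $u\leq u_0$ on at least half of the volume of $M$, then $u\leq u_0+C\alpha$ on $M$. If $j,j'\geq1$ and $f,f'$ are vectors of any length with entries in $A_j$ and $A_{j'}$ respectively, then
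\begin{gather}
\vol\{|f|<e^{-t}\sup|f|\}\leq Cj/t,\label{remez}\\
\sup|f|\leq e^{Cj}\|f\|,\qquad \sup|f|\cdot\sup|f'|\leq e^{C(j+j')}\|f\otimes f'\|.\label{product}
\end{gather}
\end{lemma}

\begin{proof}
The first inequality holds because $t\alpha+e^{t\Delta_\C}u$ is non-decreasing in $t$. The second holds because the Green function of $M$ is bounded below. For $f\neq0$ we have $\Delta_\C\log|f|^2\geq-nj$. Hence \eqref{remez} follows from Markov's inequality and \eqref{product} from Jensen's inequality.
\end{proof}

For $y\geq1$ define
$$
B_y(x)=\exp\left(n+\int_Mp_{1/y}(x,\cdot)\log p_{1/y}(x,\cdot)\right)
$$
and
$$
P(y)=\frac{d_M}{n!}y^n+\frac{c_1(M)\cdot c_1(L)^{n-1}}{2(n-1)!}y^{n-1}.
$$

\begin{lemma}\label{entropy}
One has $cy^n\leq B_y\leq Cy^n$ and $\left|\int_MB_y-P(y)\right|\leq Cy^{n-3/2}$.
\end{lemma}

\begin{proof}
We may assume that $y$ is large. The function $p_{1/y}$ is the Riemannian heat kernel at time $\tau=1/(2y)$. A cut-off parametrix $\tilde p\geq0$ of high enough order differs from it by $O(\tau^4)$ uniformly \cite[Chapter 2]{BGV92}. Hence $\int\tilde p=1+O(\tau^4)$, and the entropies of $\tilde p$ and $p_{1/y}$ differ by $O(\tau^2)$. In normal coordinates $X$ near $x$, the standard expansions are
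\begin{align*}
\log\tilde p&=-n\log(4\pi\tau)-\frac{|X|^2}{4\tau}+\frac{\Ric(X,X)}{12}+\frac{\tau\Sc}6+O(\mathsf e),\\
\tilde p\,dV&=\frac{e^{-|X|^2/4\tau}}{(4\pi\tau)^n}\left(1-\frac{\Ric(X,X)}{12}+\frac{\tau\Sc}6+O(\mathsf e)\right)dX,
\end{align*}
where $\mathsf e=|X|^3+\tau|X|+\tau^2$. The Gaussian means of $|X|^2/4\tau$, of $\Ric(X,X)$ and of their product are $n$, $2\tau\Sc$ and $2(n+1)\tau\Sc$. Therefore
$$\int_M\tilde p\log\tilde p=-n\log(4\pi\tau)-n+\frac\tau2\Sc(x)+O(\tau^{3/2}),$$
that is,
$$B_y=\left(\frac y{2\pi}\right)^n\left(1+\frac{\Sc}{4y}+O(y^{-3/2})\right).$$
It remains to use $\vol(M)=(2\pi)^nd_M/n!$ and $\int_M\Sc=2(2\pi)^nc_1(M)\cdot c_1(L)^{n-1}/(n-1)!$.
\end{proof}

\begin{lemma}\label{bergman}
Let $z\in\mathbb R$ and $y=j+z\geq1$.
\begin{enumerate}
\item Let $h$ be a metric on $E$ with $S^h\leq nzh+h_0$, and let $0<\tau\leq1$. If $s\in V_j$ satisfies $\|s\|_h=1$ and $\sup|s|\leq\tau$, then $|s|_h^2\leq(1+C\tau)B_y$.
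\item If $\cF$ is torsion-free and $\nu_{\max}(\cF)\leq z$, then $h^0(\cF\otimes L^j)\leq\rk(\cF)\int_MB_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{bochner}, $u=\log(|s|_h^2+\tau)$ satisfies $\Delta_\C u\geq-ny-\tau$. For $\mathsf p=p_{1/y}(x,\cdot)$, Jensen's inequality gives
$$\int_M\mathsf p\,u\leq\log\int_Me^u+\int_M\mathsf p\log\mathsf p.$$
Thus \eqref{submean} with $t=1/y$ yields $u(x)\leq\log B_y(x)+\tau+\log(1+\tau\vol(M))$.

(2) Filter $\cF$ by stable torsion-free factors and take their double duals. This reduces the claim to a stable reflexive sheaf with $\nu(\cF)\leq z$. By \cite[Theorems 2 and 3]{BS94}, such a sheaf has a metric with $K^h=n\nu(\cF)\id$ on its locally free locus, for which holomorphic sections have bounded norm. The bounded function $\log(|s|_h^2+\tau)$ then satisfies $\Delta_\C\log(|s|_h^2+\tau)\geq-ny$ across the singular set. Arguing as in (1) and letting $\tau\to0$, we get $|s|_h^2\leq B_y\|s\|_h^2$. Hence an orthonormal basis $\{s_i\}$ of sections satisfies $\sum|s_i|_h^2\leq\rk(\cF)B_y$, and we integrate.
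\end{proof}

The next lemma shows that small eigenvalues of $H$ produce many small sections.

\begin{lemma}\label{counting}
Suppose that $S^h\leq nzh+h_0$, $j\geq1$ and $y=j+z\geq1$. Let $t\geq0$ and $0<\tau\leq1$, and put $k_t(x)=\#\{i:\ell_i(x)\leq t\}$. Then there is a subspace $V'\subset V_j$ on which $\|s\|_h^2\leq\tau^{-2}e^{t+Cj}\|s\|^2$, and
$$\dim V'\geq\dim V_j-\int_M(r-k_t)B_y-C\tau(ry^n+\dim V_j).$$
\end{lemma}

\begin{proof}
Let $C_1$ be the constant in \eqref{product}. Diagonalize $\|\cdot\|_h^2$ with respect to $\|\cdot\|^2$ and write $V_j=V'\oplus V^+$, where $V^+$ is spanned by the eigenvectors with eigenvalue larger than $\tau^{-2}e^{t+2C_1j}$. If $s\in V^+$ and $\|s\|_h=1$, then $\sup|s|\leq\tau$ and $e^t\|s\|^2\leq\tau$.

Let $\pi$ be the spectral projection of $H$ for the eigenvalues at most $e^t$. It is orthogonal for both $h$ and $h_0$. For an $h$-orthonormal basis $\{s_i\}$ of $V^+$ we have $\|\pi s_i\|_h^2\leq e^t\|s_i\|^2\leq\tau$. By Lemma \ref{bergman}(1), evaluation at $x$ has squared operator norm at most $(1+C\tau)B_y(x)$ on $V^+$, so
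$$\sum_i|(\id_E-\pi)s_i|_h^2\leq(1+C\tau)(r-k_t)B_y.$$
Integrating and adding the two contributions, we obtain the required upper bound for $\dim V^+$.
\end{proof}

\begin{lemma}\label{algebra}
Put $\rho=q-r$.
\begin{enumerate}
\item There are sections $c_i\in V_{d\rho}$ such that $\sum_i|c_i|_h^2=|\wedge^\rho\Psi|^2\tr H$ for every metric $h$ on $E$.
\item One has $-N^2\leq\nu\leq0$, and $|\dim V_j-rP(j+\nu)|\leq CN^Cj^{n-2}$ for $j\geq N^3+C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\psi$ be the wedge product of $\rho$ rows of $\Psi$, and let $\iota_\psi:\wedge^{\rho+1}\C^q\to\C^q\otimes L^{d\rho}$ be contraction with $\psi$. Since $\psi$ is decomposable, $\iota_\psi\iota_\psi^*$ is $|\psi|^2$ times the orthogonal projection onto $E$. Take for the $c_i$ the images of the standard basis vectors under all the maps $\iota_\psi$.

(2) The bundle $E^*$ is globally generated. So is $\det E\otimes L^{d\rho}$, because $\cO_M^{\oplus q}/E$ is a subbundle of $(L^d)^{\oplus p}$. This gives the bounds on $\nu$. Griffiths' vanishing theorem \cite[Section 7.3]{Laz04} states that $K_M\otimes G\otimes\det G\otimes A$ has no higher cohomology if $G$ is globally generated and $A$ is an ample line bundle. Take $G=\wedge^{r-1}E^*=E\otimes\det E^*$ and $A=K_M^{-1}\otimes(\det E)^r\otimes L^j$. It follows that $\dim V_j=\chi(E\otimes L^j)$ for $j\geq j_0=N^3+C$.

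At $j_0,\dots,j_0+n$ this polynomial takes values between $0$ and $Cqj_0^n$. By interpolation, its coefficients are at most $CN^C$ in absolute value. By the Riemann--Roch theorem, its two leading coefficients are those of $rP(j+\nu)$.
\end{proof}

We now fix the parameters and define $\Phi_T$. In the following, $z$ ranges over $|z|\leq2N^2$. By Lemmas \ref{entropy} and \ref{algebra}, there is an integer $j_1$ with $4N^2\leq j_1\leq CN^C$ and
\begin{equation}\label{j1}
|\dim V_{j_1}-ra_{j_1}|+r\left|\int_MB_{j_1+z}-a_{j_1}\right|\leq\frac{a_{j_1}}4.
\end{equation}
We take $j_1$ so large that, for $j\geq j_1$, the bundle $L^j$ has no higher cohomology and its sections are restrictions of polynomials. Next choose $j_2$ with $j_1\leq j_2\leq Crj_1$ and
\begin{equation}\label{j2}
(r-1)a_{j_1+j_2}<ra_{j_2}.
\end{equation}
We treat two cases in parallel. Each comes with a Hermitian space $U$, a pairing $\langle\cdot,\cdot\rangle:U\otimes\cO_M^{\oplus q}\to L^{j_2}$, and numbers $\delta$, $z_*$, $\nu_*$.

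\smallskip
\noindent\emph{Case (S), the test for stability.} Choose $I\subset\{1,\dots,q\}$ with $|I|=r$ such that the projection $E\to\cO_M^{I}$ is generically an isomorphism. Let $U=A_{j_2}^I$ and $\langle\xi,s\rangle=\sum_{i\in I}\xi_is_i$. No nonzero $\xi\in U$ vanishes on $E$. Put
\begin{equation}\label{case S}
\cG=\ker(E\otimes U\to L^{j_2}),\qquad\delta=\frac1{r^2d_M\dim U},\qquad z_*=\nu+\frac\delta{10r},\qquad\nu_*=\nu.
\end{equation}

\noindent\emph{Case (SS), the test for semistability.} Given $0<\gamma\leq1$, let $U=\C$ with the zero pairing. Put
$$\cG=E,\qquad\delta=\frac\gamma{nr},\qquad z_*=\nu-r\delta,\qquad\nu_*=\nu+\delta.$$

In both cases $\delta\leq1$, and
\begin{equation}\label{slopes}
r\nu-(r-k)z_*\geq k\nu_*-\delta/10\qquad\text{for }0\leq k<r.
\end{equation}
The letter $\Pi$ will stand for a quantity of the form $C(N/\delta)^C$, which may change from line to line. In case (S) we have $\Pi\leq CN^C$.

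For an integer $j_3\geq j_2$ set
$$w=\frac{d_M\,j_3^{n-1}}{(n-1)!},\qquad\phi(z)=P(j_3)+zw.$$
By Lemmas \ref{entropy} and \ref{algebra}, the left side of the next inequality is at most $CN^Cj_3^{n-3/2}$. We can therefore fix $j_3\leq\Pi$ such that
\begin{equation}\label{j3}
|\dim V_{j_3}-r\phi(\nu)|+r\left|\int_MB_{j_3+z}-\phi(z)\right|\leq\frac{\delta w}{20}.
\end{equation}
We also require that $w\leq\phi(z)\leq Cj_3w$, and that $\int_\Omega B_{j_3+z}\geq w$ whenever $\vol(\Omega)\geq\vol(M)/2$. From \eqref{j1}, \eqref{slopes} and \eqref{j3} we obtain, for $0\leq k<r$,
\begin{equation}\label{dimension count}
\begin{aligned}
\dim V_{j_1}-(r-k)\int_MB_{j_1+z_*}&\geq\left(k-\tfrac14\right)a_{j_1},\\
\dim V_{j_3}-(r-k)\int_MB_{j_3+z_*}&\geq k\phi(\nu_*)-\tfrac3{20}\delta w.
\end{aligned}
\end{equation}

Since $a_{j_3+j}/a_j\leq1+Cj_3/j$ for $j\geq j_3$, there is $j_4$ with $j_3\leq j_4\leq\Pi$ and $a_{j_3+j_4}\phi(\nu_*-3\delta/5)<a_{j_4}\phi(\nu_*-\delta/5)$. Put
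$$b_1=\left\lceil\frac{5a_{j_4}}{\delta w}\right\rceil,\qquad b_2=\left\lceil\frac{b_1\phi(\nu_*-4\delta/5)}{a_{j_4}}\right\rceil,\qquad b_3=b_2\,q\,a_{j_3+j_4}\dim U.$$
Then $b_2a_{j_4}\leq b_1\phi(\nu_*-3\delta/5)$, and so
\begin{equation}\label{ratio}
b_1\phi(\nu_*-4\delta/5)\leq b_2a_{j_4},\qquad b_2a_{j_3+j_4}<b_1\phi(\nu_*-\delta/5).
\end{equation}
Define
$$\Theta:A_{j_3}^q\otimes U\to(A_{j_3+d}^p\otimes U)\oplus A_{j_2+j_3},\qquad\Theta(s\otimes\xi)=(\Psi s\otimes\xi,\langle\xi,s\rangle).$$
Its kernel is $H^0(M,\cG\otimes L^{j_3})$. For a $b_2b_3\times b_1b_3$ matrix $T$ with entries in $A_{j_4}$, set
\begin{equation}\label{test matrix}
\Phi_T(v)=\left(\Theta v_1,\dots,\Theta v_{b_1b_3},\,Tv\right),\qquad v\in\left(A_{j_3}^q\otimes U\right)^{b_1b_3}.
\end{equation}
Here $Tv\in(A_{j_3+j_4}^q\otimes U)^{b_2b_3}$. All these spaces have dimension at most $\Pi$ and carry their $L^2$-norms. Let $\|T\|$ be the maximum over $M$ of the operator norm of $T$, and put
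$$\sigma(T)=\frac{\min_{\|v\|=1}\|\Phi_Tv\|}{1+\|T\|}.$$
Theorem \ref{criterion} refers to case (S).

For $1\leq k<r$, we say that a pair of subspaces $V''\subset V_{j_1}$, $V'\subset V_{j_3}$ is \emph{$k$-large} if
$$\dim V''\geq\left(k-\tfrac12\right)a_{j_1},\qquad\dim V'\geq k\phi(\nu_*-\delta/5).$$
When $\sigma(T)>0$, such a pair cannot lie in a subsheaf of rank $k$, even approximately.

\begin{prop}\label{rank}
Let $(V'',V')$ be $k$-large. Then there are sections $s_1,\dots,s_k\in V''$ and $s_{k+1}\in V'$ with $\|s_i\|=1$ such that, for every $T$,
$$\sup_M|s_1\wedge\dots\wedge s_{k+1}|\geq e^{-\Pi}\sigma(T).$$
\end{prop}

\begin{proof}
Let $\beta_1(x)\geq\dots\geq\beta_q(x)$ be the squared singular values of evaluation at $x$ on $V''$. Each is bounded by the Bergman function of $A_{j_1}$, whose integral is $a_{j_1}$. Hence
$$\left(k-\tfrac12\right)a_{j_1}\leq\dim V''=\int_M\sum_i\beta_i\leq(k-1)a_{j_1}+q\int_M\beta_k.$$
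So $\beta_k\geq c/q$ at some point. Let $s_1,\dots,s_k\in V''$ be the first $k$ singular vectors at that point. Then $\theta=s_1\wedge\dots\wedge s_k$ satisfies $\sup|\theta|\geq e^{-\Pi}$. Put
$$\eta=\max\{\|\theta\wedge s\|:s\in V',\ \|s\|=1\}.$$
It suffices to show that $\sigma(T)\leq e^\Pi\eta$.

We first find a unit vector $\xi\in U$ with
\begin{equation}\label{xi}
\|\Theta(s\otimes\xi)\|\leq e^\Pi\eta\|s\|\qquad\text{for all }s\in V'.
\end{equation}
In case (SS) the left side is zero. In case (S), by \eqref{j2}, the linear equations $\langle\xi,s_1\rangle=\dots=\langle\xi,s_k\rangle=0$ have a solution $\xi$ of norm one. The contraction of $\theta\wedge s$ with $\xi$ is then $\pm\langle\xi,s\rangle\theta$. Thus $|\langle\xi,s\rangle||\theta|\leq|\xi||\theta\wedge s|$. Since $\Psi s=0$, \eqref{xi} follows from \eqref{product}.

Next consider the map $f\mapsto\theta\wedge f$ on $A_{j_3+j_4}^q$. Choose a set $J$ of $k$ indices such that the component $\theta_J$ satisfies $\sup|\theta_J|\geq2^{-q}\sup|\theta|$. If $f_i=0$ for all $i\in J$, then the products $\pm\theta_Jf_i$, $i\notin J$, are components of $\theta\wedge f$. For such $f$, \eqref{product} gives $\|\theta\wedge f\|\geq e^{-\Pi}\|f\|$. These $f$ form a subspace $W$ of codimension $ka_{j_3+j_4}$.

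By \eqref{ratio}, $b_1b_3\dim V'>b_2b_3ka_{j_3+j_4}$. Hence there is a unit vector $\mathbf s\in(V')^{b_1b_3}$ such that all components of $T\mathbf s$ lie in $W$. The entries of $T$ are scalar sections, so $T$ commutes with $\theta\wedge{}$. Therefore
$$\|T\mathbf s\|\leq e^\Pi\|\theta\wedge T\mathbf s\|=e^\Pi\|T(\theta\wedge\mathbf s)\|\leq e^\Pi\|T\|\eta.$$
Together with \eqref{xi}, this gives $\|\Phi_T(\mathbf s\otimes\xi)\|\leq e^\Pi(1+\|T\|)\eta$.
\end{proof}

We can now prove the main estimate, a Harnack inequality for Hermitian metrics.

\begin{thm}\label{harnack}
Suppose that $\sigma(T)>0$. Let $h$ be a metric on $E$ with $S^h\leq nz_*h+h_0$. If $t\geq0$ and $\ell_1\leq t$ on at least half of the volume of $M$, then
$$\sup_M\ell_r\leq t+\Pi+2\mathfrak c(\Psi)+2r\log^+\frac1{\sigma(T)}.$$
\end{thm}

\begin{proof}
Write $\sigma=\min\{1,\sigma(T)\}$. Choose $\tau\leq\min\{1,\vol(M)/2\}$ with $\tau^{-1}\leq\Pi$ so that, for $j\in\{j_1,j_3\}$ and $y=j+z_*$,
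\begin{equation}\label{tau}
C\tau(ry^n+\dim V_j)+r\tau\sup B_y\leq\min\{1/4,\ \delta w/20\}.
\end{equation}
Here $C$ is the constant of Lemma \ref{counting}. Set $t_0=t$. We show by induction on $k=0,\dots,r-1$ that
\begin{equation}\label{induction}
\ell_{k+1}\leq t_{k+1}:=t_k+\Pi+2\log(1/\sigma)\quad\text{outside a set of volume at most }\tau,
\end{equation}
where $\Pi$ does not depend on $k$.

We claim that at step $k$ there are sections $s_1,\dots,s_{k+1}\in V_{j_1}\cup V_{j_3}$ with
\begin{equation}\label{sections}
\|s_i\|=1,\qquad\|s_i\|_h^2\leq e^{t_k+\Pi},\qquad\sup_M|s_1\wedge\dots\wedge s_{k+1}|\geq e^{-\Pi}\sigma.
\end{equation}
For $k=0$, apply Lemma \ref{counting} with $j=j_3$. Since $k_t\geq1$ on half of the volume, \eqref{dimension count} and \eqref{tau} give $\dim V'\geq w-\delta w/5>0$. Any unit vector of $V'$ satisfies \eqref{sections}. For $k\geq1$, apply Lemma \ref{counting} with threshold $t_k$, for both $j=j_1$ and $j=j_3$. The induction hypothesis gives
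$$\int_M(r-k_{t_k})B_y\leq(r-k)\int_MB_y+r\tau\sup B_y.$$
By \eqref{dimension count} and \eqref{tau}, the two subspaces obtained form a $k$-large pair. Proposition \ref{rank} now proves the claim.

By \eqref{remez} and Markov's inequality, outside a set of volume at most $\tau$ we have
$$|s_i|_h^2\leq e^{t_k+\Pi}\quad\text{for all }i,\qquad|s_1\wedge\dots\wedge s_{k+1}|\geq e^{-\Pi}\sigma.$$
At such a point, let $\pi$ be the orthogonal projection onto the span of the first $k$ eigenvectors of $H$. Then $|s_i-\pi s_i|^2\leq e^{t_k+\Pi-\ell_{k+1}}$ and $\pi s_1\wedge\dots\wedge\pi s_{k+1}=0$. Since $|s_i|\leq e^\Pi$, replacing $s_i$ by $\pi s_i$ one factor at a time gives
$$e^{-2\Pi}\sigma^2\leq|s_1\wedge\dots\wedge s_{k+1}|^2\leq e^{t_k+\Pi-\ell_{k+1}}.$$
This proves \eqref{induction}.

It remains to remove the exceptional set. Let $\Lambda=\max_M|\wedge^\rho\Psi|^2$ and, with the sections of Lemma \ref{algebra}(1), put
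$$u=\log\Big(\sum_i|c_i|_h^2+r\Lambda\Big)=\log\left(|\wedge^\rho\Psi|^2\tr H+r\Lambda\right).$$
Since $\sum|c_i|^2\leq r\Lambda$, \eqref{bochner} gives $\Delta_\C u\geq-n(d\rho+|z_*|)-1$. On half of the volume, $u\leq t_r+\log(2r\Lambda)$. By Lemma \ref{mean value}, $\log\tr H\leq t_r+\Pi+2\mathfrak c(\Psi)$ on all of $M$.
\end{proof}

The matching lower bound is elementary. A \emph{median} of $\ell_1$ is a number $t$ such that each of the sets $\{\ell_1\leq t\}$ and $\{\ell_1\geq t\}$ has at least half of the volume.

\begin{lemma}\label{lower}
If $S^h\geq-\alpha h$ with $\alpha\geq0$, and $t$ is a median of $\ell_1$, then $\inf_M\ell_1\geq t-\log r-C\alpha$.
\end{lemma}

\begin{proof}
The coordinate functions of $\C^q$ are holomorphic sections of $E^*$. The sum of their squared norms for the metric dual to $h$ is $\tr H^{-1}$. Hence $\Delta_\C\log\tr H^{-1}\geq-\alpha$, and Lemma \ref{mean value} applies.
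\end{proof}

\section{The proof of Theorem \ref{main}}

We first show that $\Phi_T$ is injective for some $T$, and then estimate $\sigma(T)$ and $\mathfrak c(\Psi)$ by arithmetic.

We recall two results of Wang, Yang and Yau \cite[Theorems 1.1 and 1.3]{WYY26}. If $E$ is semistable, $\lambda<\lambda_E$ and $h'$ is a Hermitian metric, then the equation $S^h=\lambda h+h'$ has a unique solution $h$. Thus the metrics in Theorem \ref{main}(2) and in \eqref{iteration} exist. Moreover, for any real $\lambda$ and any metrics $h,h'$,
\begin{equation}\label{comparison}
S^h-\lambda h\leq S^{h'}-\lambda h'\quad\text{and}\quad S^{h'}-\lambda h'>0\qquad\Longrightarrow\qquad h\leq h'.
\end{equation}

Let $X,Y$ be finite-dimensional complex vector spaces and let $\cB\subset\operatorname{Hom}(X,Y)$ be a linear subspace. A subspace $Z\subset X$ is \emph{shrunk} if the span $\cB(Z)$ of all its images has dimension less than $\dim Z$.

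\begin{lemma}[{\cite{Kin94}, \cite[Theorem 1.8]{DM17}}]\label{blow-up}
If $\cB$ has no shrunk subspace and $b\geq\dim Y$, then $\cB\otimes\operatorname{End}(\C^b)$ contains an injective map.
\end{lemma}

\begin{proof}
Suppose first that $\dim X=\dim Y$. By King's criterion, a basis of $\cB$ lies outside the null cone of the left-right action, and the assertion is the cited theorem of Derksen and Makam. In general $\dim X\leq\dim Y$. Replace $X$ by a space $X\oplus X'$ of the same dimension as $Y$, and $\cB$ by $\cB\oplus\operatorname{Hom}(X',Y)$. This creates no shrunk subspace, because a subspace not contained in $X$ is mapped onto $Y$.
\end{proof}

\begin{prop}\label{existence of T}
Assume that $E$ is stable in case (S), or semistable in case (SS). Then $\Phi_T$ is injective for some $T$.
\end{prop}

\begin{proof}
We claim that $\nu_{\max}(\cG)\leq\nu_*-\delta$. In case (SS) this is semistability. In case (S), suppose that $\cF\subset\cG\subset E\otimes U$ is stable with $\nu(\cF)\geq\nu$. Every nonzero map $\cF\to E$ is then an isomorphism in codimension one. Since $E$ is simple, $\cF$ agrees generically with $E\otimes\xi$ for some nonzero $\xi\in U$. But then $\xi$ vanishes on $E$, which is impossible. So $\nu_{\max}(\cG)<\nu$. Degrees are integers and $\rk(\cG)\leq r\dim U$, so the difference is at least $\delta$.

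Let $\cB$ be the space of $b_2\times b_1$ matrices with entries in $A_{j_4}$, acting from $X=(\ker\Theta)^{b_1}$ to $Y=(A_{j_3+j_4}^q\otimes U)^{b_2}$. Given $0\neq Z\subset X$, let $Z_0\subset\ker\Theta$ be the span of the components of its elements. Let $k$ be the rank of the subsheaf of $\cG$ generated by $Z_0$. By Lemma \ref{bergman}(2) and \eqref{j3},
$$\dim Z\leq b_1\dim Z_0\leq b_1k\,\phi(\nu_*-4\delta/5).$$
On the other hand, $\cB(Z)=(A_{j_4}\cdot Z_0)^{b_2}$. This has dimension at least $b_2ka_{j_4}$, because $Z_0$ contains $k$ generically independent sections. By \eqref{ratio}, $Z$ is not shrunk. Since $b_3=\dim Y$, Lemma \ref{blow-up} gives a matrix $T$ which is injective on $(\ker\Theta)^{b_1b_3}$. This means that $\Phi_T$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
We work in case (S). If $E$ is stable, Proposition \ref{existence of T} provides $T$. If $E$ is not stable, its Harder--Narasimhan or Jordan--H\"older filtration contains a saturated subsheaf $\cF$ of rank $0<k<r$ with $\nu_{\max}(E/\cF)\leq\nu\leq z_*$. Apply Lemma \ref{bergman}(2) to $E/\cF$. By \eqref{dimension count}, the spaces $H^0(\cF\otimes L^{j_1})$ and $H^0(\cF\otimes L^{j_3})$ form a $k$-large pair. Any $k+1$ of their elements have zero wedge product. By Proposition \ref{rank}, $\sigma(T)=0$ for every $T$.

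Now let $\sigma(T)>0$, and scale $h_E$ so that $0$ is a median of $\ell_1$. Theorem \ref{harnack} and Lemma \ref{lower} give \eqref{main estimate} with the constant \eqref{D formula}.
\end{proof}

The Harnack inequality also controls the linearized equation.

\begin{lemma}\label{gap lemma}
Let $E$ be stable, let $D$ be as in \eqref{D formula}, and put $\eps_0=n\delta/(10r)$ with $\delta$ as in \eqref{case S}. The first eigenvalue $\lambda_1$ of $\Box=\bp^*\bp$ on trace-free endomorphisms of $(E,h_E)$ satisfies $\lambda_1\geq\eps_0e^{-3D}$.
\end{lemma}

\begin{proof}
Since $E$ is simple, $\lambda_1>0$. The bundle $\operatorname{End}E\cong\operatorname{End}E^*$ has zero mean curvature, so $\Box$ commutes with taking adjoints. Choose a trace-free Hermitian endomorphism $u$ of $E^*$ with $\Box u=\lambda_1u$, scaled so that the minimum over $M$ of its eigenvalues is $-1$. Put $\kappa=\lambda_1/\eps_0$ and $G=(1+\kappa)\id+u\geq\kappa\id$. Consider the metric $h^*=h_E^*(G\,\cdot,\cdot)$ on $E^*$. With $\nabla$ the Chern connection of $h_E^*$,
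$$S^{h^*}+\lambda_Eh^*=h_E^*\left(\left(\Box G+g^{i\bar j}\nabla_{\bar j}G\circ G^{-1}\circ\nabla_iG\right)\cdot,\cdot\right)\geq-\lambda_1h_E^*\geq-\eps_0h^*.$$
So the dual metric $h$ on $E$ satisfies $S^h\leq(\lambda_E+\eps_0)h=nz_*h$.

The largest eigenvalue of $h\cdot h_E^{-1}$ reaches $1/\kappa$. The smallest is at most $1$ everywhere, because $u$ is trace-free. By \eqref{main estimate}, the metric $h$ has $\sup\ell_r\geq\log(1/\kappa)-D$ and $\ell_1\leq D$ on $M$. Theorem \ref{harnack} with $t=D$ gives $\log(1/\kappa)\leq3D$.
\end{proof}

\begin{lemma}\label{liouville}
Under the arithmetic hypotheses of Theorem \ref{main}, $\mathfrak c(\Psi)\leq\Pi\Ht(\Psi)$. If some $\Phi_T$ is injective, then $T$ can be chosen with $\sigma(T)\geq e^{-\Pi\Ht(\Psi)}$.
\end{lemma}

\begin{proof}
Call a matrix \emph{controlled} if it has at most $\Pi$ rows and columns and equals $X/\Delta$, where $\Delta\neq0$ and the entries of $X$ are algebraic integers of $\Bbbk$ whose conjugates are all bounded by $e^{\Pi(1+\log B)}$. The minors of $X$ obey a bound of the same form. The product of the conjugates of a nonzero algebraic integer has absolute value at least one. Hence $\Delta$ and all nonzero minors of $X$ have absolute value at least $e^{-\Pi\Ht(\Psi)}$. By Cramer's rule, the least singular value of an injective controlled matrix is at least $e^{-\Pi\Ht(\Psi)}$.

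For $j_1\leq j\leq\Pi$, choose a basis of $A_j$ consisting of monomials. Complete it to a basis of the polynomials of degree $j$ by monomial multiples of fixed integral generators of the ideal of $M$. The matrix of this basis has bounded integral entries. By Cramer's rule, the restriction map from polynomials to $A_j$ is controlled, with entries bounded by $e^\Pi$.

The coordinate norm and the $L^2$-norm on $A_j$ agree up to a factor $e^\Pi$. One inequality is clear. For the other, recall that holomorphic functions on the affine cone over $M$ extend to $\C^{n_0+1}$. By the open mapping theorem, the extension can be bounded on the unit polydisc by $C$ times the supremum of the function on a fixed compact part of the cone. Taking homogeneous parts, we see that every $f\in A_j$ is the restriction of a polynomial with coefficients at most $C^j\sup|f|$. Now use \eqref{product}.

If some $\Phi_T$ is injective, then a maximal minor of $\Phi_T$ is a nonzero polynomial of degree at most $\Pi$ in the coordinates of $T$. It is therefore nonzero at a point with integer coordinates between $0$ and $\Pi$. For this $T$, the matrix $\Phi_T$ is controlled and injective, and $\|T\|\leq e^\Pi$. This proves the bound for $\sigma(T)$.

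For $\mathfrak c(\Psi)$ we may assume $\rho=q-r\geq1$. The $\rho\times\rho$ minors of $\Psi$ have no common zero on $M$, so neither do $n+1$ general linear combinations of them. Put $j=nd\rho+j_1$. The Koszul complex of these combinations shows that $A_{j+d\rho}$ is spanned by products of minors with monomials of degree $j$. Choose a basis among these products; its matrix is controlled. Consequently each $x_i^{j+d\rho}$ is, on $M$, a combination of at most $\Pi$ such products, with coefficients at most $e^{\Pi\Ht(\Psi)}$. Since $\max_i|x_i|\geq c$ on $M$, we get $\min_M|\wedge^\rho\Psi|\geq e^{-\Pi\Ht(\Psi)}$. The bound $\max_M|\wedge^\rho\Psi|\leq e^{\Pi\Ht(\Psi)}$ is immediate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) In case (S) both $\Pi$ and $1/\eps_0$ are at most $CN^C$. The estimate \eqref{main estimate} follows from Theorem \ref{criterion} and Lemma \ref{liouville}. After increasing $C$, \eqref{gap} follows from Lemma \ref{gap lemma} for the trace-free part of $u$ and from the Poincar\'e inequality of $M$ for its trace.

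(2) We work in case (SS), where $nz_*=\lambda_E-\gamma$ and $\Pi\leq C(N/\gamma)^C$. Since $E$ is a subbundle of a flat bundle, $S^{h_0}\leq0$. Thus \eqref{comparison} gives $h_0\leq(\gamma+|\lambda_E|)h$, which is the lower bound.

Integrating the trace of the equation, we find $\int_M\tr H^{-1}=r\gamma\vol(M)$. Hence $\inf\ell_1\leq\log(1/\gamma)$. Since $S^h\geq(\lambda_E-\gamma)h$, Lemma \ref{lower} shows that a median of $\ell_1$ is at most $\Pi$. The upper bound now follows from Theorem \ref{harnack}, Proposition \ref{existence of T} and Lemma \ref{liouville}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{decision}]
Gaussian elimination on the value of $\Psi$ at a fixed algebraic point of $M$ gives $r$ and a set $I$ as in case (S). We may assume $r\geq2$. The dimensions of $V_j$ for $j_0\leq j\leq j_0+n$ give the Hilbert polynomial, and hence $\nu$. The integers $j_1,\dots,j_4$ only have to be large enough in turn, so they can be taken to be fixed polynomials in $N$. The space $\cB$ in the proof of Proposition \ref{existence of T} is then computed by rational linear algebra of polynomial size.

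That proof shows that if $E$ is stable then $\cB$ has no shrunk subspace, and that if $\cB$ has no shrunk subspace then some $\Phi_T$ is injective. By Theorem \ref{criterion}, $E$ is therefore stable exactly when $\cB$ has no shrunk subspace. After the reduction to square matrices in Lemma \ref{blow-up}, this property is decided in deterministic polynomial time by the main theorem of \cite{GGOW20}.
\end{proof}

\section{The proof of Theorem \ref{iteration theorem}}

Let $E$ be semistable. Following \cite{FXYY26}, put $Q_m=h_{m-1}\cdot h_m^{-1}$. Then \eqref{iteration} reads
\begin{equation}\label{Q equation}
K^{h_m}-\lambda_E\id_E=\mu(Q_m-\id_E),
\end{equation}
and so $\int_M\tr Q_m=r\vol(M)$. We write $\|\log Q_m\|_{L^1}$ for the integral of the largest absolute value of an eigenvalue of $\log Q_m$.

\begin{lemma}\label{Q lemma}
The sequence $\|\log Q_m\|_{C^0}$ is non-increasing. If $\alpha=\mu+|\lambda_E|$, then for $m\geq2$ and $0<t\leq1$,
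\begin{equation}\label{interpolation}
\|\log Q_m\|_{C^0}\leq t\alpha+Ct^{-n}\|\log Q_m\|_{L^1}.
\end{equation}
\end{lemma}

\begin{proof}
As in \cite[Lemma 2.1]{FXYY26}, \eqref{comparison} shows that $h_{m-1}\leq ah_m$ implies $h_m\leq ah_{m+1}$ for any $a>0$, and likewise for the reverse inequalities. This gives the monotonicity. Since $S^{h_0}\leq0$ and $\lambda_E\leq0$, \eqref{comparison} also gives $h_0\leq(\alpha/\mu)h_1$. Hence $0<Q_m\leq(\alpha/\mu)\id_E$ and $-\alpha\id_E\leq K^{h_m}\leq0$ for all $m\geq1$.

For $m\geq2$, apply \eqref{bochner} to the identity map of $\operatorname{Sym}^kE$, with the metrics induced by $h_m$ and $h_{m-1}$ on source and target, in either order. We get $\Delta_\C\log\tr\operatorname{Sym}^k(Q_m^{\pm1})\geq-k\alpha$. Divide by $k$ and let $k\to\infty$. It follows that the logarithm $u$ of the largest eigenvalue of $Q_m^{\pm1}$ satisfies $\Delta_\C u\geq-\alpha$. Now \eqref{interpolation} follows from \eqref{submean} and $p_t\leq Ct^{-n}$.
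\end{proof}

\begin{proof}[Proof of Theorem \ref{iteration theorem}]
(1) Let $0<\gamma\leq\min\{1,\mu/2\}$, and let $h$ be the metric of Theorem \ref{main}(2). It satisfies $S^h-(\lambda_E-\mu)h\geq(\mu-\gamma)h$. By \eqref{comparison}, $h_m\leq ah$ implies
$$h_{m+1}\leq\frac{a\mu}{\mu-\gamma}h\leq ae^{2\gamma/\mu}h.$$
Therefore $h_m\leq e^{2D_\gamma+2m\gamma/\mu}h_0$, and
$$\sum_{i=1}^m\int_M(\tr Q_i-r-\log\det Q_i)=\int_M\log\det(h_m\cdot h_0^{-1})\leq Cm\zeta,$$
where
$$\zeta=r\left(\frac{D_\gamma}m+\frac\gamma\mu\right).$$
The summands are non-negative, since $e^x-1-x\geq\frac13\min\{x^2,|x|\}$. If $m\geq2$ and $\zeta\leq1$, the same inequality gives $\|\log Q_i\|_{L^1}\leq C\zeta^{1/2}$ for some $2\leq i\leq m$. Lemma \ref{Q lemma} with $t=\zeta^{1/(2n+2)}$ yields
$$\|\log Q_m\|_{C^0}\leq C(1+\alpha)\zeta^{1/(2n+2)}.$$
By \eqref{Q equation}, the desired estimate holds as soon as $\zeta\leq\zeta_0$, where
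$$\zeta_0=c\left(\frac\eps{(1+\mu)(1+\alpha)}\right)^{2n+2}.$$
Take $\gamma=\min\{1,\mu\}\zeta_0/(2r)$. Then $\zeta\leq\zeta_0$ for all $m\geq2rD_\gamma/\zeta_0$, and this threshold is at most $C(N_\mu/\eps)^C\Ht(\Psi)$.

(2) Let $D$ and $h_E$ be as in Theorem \ref{main}(1). Multiples of $h_E$ are fixed by the iteration, so \eqref{comparison} gives $e^{-D}h_E\leq h_m\leq e^Dh_E$ for all $m$. Put
$$\cE_m=\int_M\tr\left((K^{h_m}-\lambda_E\id_E)^2\right)=\mu^2\int_M\tr\left((Q_m-\id_E)^2\right).$$
The energy computation in the proof of \cite[Lemma 2.1]{FXYY26} shows that
$$\cE_m-\cE_{m+1}\geq2\mu\int_M\left|Q_{m+1}^{-1/2}\cdot\partial^{h_m}Q_{m+1}\right|_{h_m}^2.$$
Here $Q_{m+1}$ is $h_m$-self-adjoint, and its eigenvalues lie between $e^{-2D}$ and $e^{2D}$. Applying \eqref{gap} to $Q_{m+1}-\id_E$, we obtain
$$\cE_m-\cE_{m+1}\geq\mu e^{-CD}\int_M|\bp Q_{m+1}|_{h_E}^2\geq\mu e^{-CD}\int_M|Q_{m+1}-\id_E|_{h_E}^2\geq\mu^{-1}e^{-CD}\cE_{m+1}.$$
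Also $\cE_1\leq C\mu^2re^{4D}$. Hence there is $D_1\leq CN_\mu^C\Ht(\Psi)$ with
$$\|\log Q_m\|_{L^1}\leq e^{D_1}\exp\left(-e^{-D_1}m\right)\qquad\text{for }m\geq1.$$
Take $t=\exp(-e^{-D_1}m/(n+1))$ in \eqref{interpolation}. For $m\geq2$ this gives
$$\|\log Q_m\|_{C^0}\leq(\alpha+Ce^{D_1})\exp\left(-\frac{e^{-D_1}m}{n+1}\right).$$
Finally, $\|\log(h_m\cdot h_\infty^{-1})\|_{C^0}\leq\sum_{i>m}\|\log Q_i\|_{C^0}$. Summing the geometric series proves (2).
\end{proof}

\end{document}
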